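\documentclass[a4paper,12pt]{amsart}

\usepackage[utf8]{inputenc}
\usepackage{amsfonts,amssymb,amsmath,amsthm}
\usepackage{a4wide}
\numberwithin{equation}{section}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{observation}[theorem]{Observation}
\newtheorem{cit}[theorem]{Citation}

\newtheorem*{main:braid}{Theorem~\ref{thrm:braid}}
\newtheorem*{main:closed}{Theorem~\ref{thrm:closed}}
\newtheorem*{main:out}{Theorem~\ref{thrm:out}}

\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}

\newcommand{\Z}{\mathbb{Z}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\Ftwo}{\mathbb{F}_2}
\newcommand{\kk}{\Bbbk}
\newcommand{\gr}{\mathcal{G}}
\newcommand{\teich}{\mathcal{T}}
\newcommand{\ol}{\overline}
\DeclareMathOperator{\F}{F}
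\DeclareMathOperator{\FP}{FP}
\DeclareMathOperator{\cd}{cd}
\DeclareMathOperator{\rk}{rk}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\Mod}{Mod}
\DeclareMathOperator{\PMod}{PMod}
\DeclareMathOperator{\Out}{Out}

\begin{document}

\title[Normal subgroups of type $\F_\infty$]{Normal subgroups of type $\F_\infty$ in pure braid groups and mapping class groups}
\author{Claude}
\date{Autonomous unpublished manuscript}


\begin{abstract}
We classify the normal subgroups of type $\F_\infty$ in the pure braid groups $P_n$. Modulo the center and up to commensurability, they are the kernels of the maps that forget punctures, and every other normal subgroup already fails to be of type $\FP_{n-2}$. From this we deduce that for $g\ge3$, a normal subgroup of type $\FP_{4g-5}$ in the mapping class group of a closed surface of genus $g$ is trivial or has finite index. We also prove the analogous statement for $\Out(F_n)$.
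\end{abstract}

\maketitle
\thispagestyle{empty}

\section*{Introduction}

A group is of type $\F_m$ if it has a classifying space with finite $m$-skeleton, and of type $\F_\infty$ if this holds for every $m$. The BNSR-invariants $\Sigma^m(G)$ of \cite{bieri87,bieri88} decide which normal subgroups of $G$ with abelian quotient are of type $\F_m$. For the pure braid group $P_n$, Koban, McCammond and Meier computed $\Sigma^1$ \cite{koban15}, and Zaremsky proved that
$$\Sigma^0(P_n)\supsetneq\Sigma^1(P_n)\supsetneq\cdots\supsetneq\Sigma^{n-2}(P_n)=\Sigma^\infty(P_n)$$
\cite{zaremsky17}. He also found, for each $0\le m\le n-3$, a normal subgroup of $P_n$ of type $\F_m$ but not $\F_{m+1}$.

The underlying question is which normal subgroups have good finiteness properties, and the invariants say nothing about it once the quotient is far from abelian. In particular they do not see the best known normal subgroups of type $\F_\infty$. To describe these, identify $P_n/Z(P_n)$ with the pure mapping class group of a sphere with puncture set $\Omega=\{1,\dots,n,\infty\}$. For $R\subseteq\Omega$ with $|R|\ge3$, let $L_R$ be the kernel of the map that forgets the punctures outside $R$. Thus $L_\Omega$ is trivial, $L_R$ is the whole group if $|R|=3$, and each $L_R$ is an iterated extension of finitely generated free groups. Our first result is that there are no other examples, whatever the quotient may be.

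\begin{main:braid}
Let $n\ge3$ and let $K$ be a normal subgroup of $P_n$. The following are equivalent.
\begin{enumerate}
\item $K$ is of type $\F_\infty$.
\item $K$ is of type $\FP_{n-2}$ over some field.
\item The image of $K$ in $P_n/Z(P_n)$ is commensurable with $L_R$ for some $R$.
\end{enumerate}
\end{main:braid}

Zaremsky's examples show that $n-2$ cannot be lowered. A closed surface has no punctures to forget, and using the braid case we prove that its mapping class group has no such subgroups beyond the obvious ones.

\begin{main:closed}
Let $g\ge3$. A normal subgroup of $\Mod(S_g)$ of type $\FP_{4g-5}$ over $\Ftwo$ is trivial or has finite index. In particular this holds for normal subgroups of type $\F_\infty$.
\end{main:closed}

So a homomorphism from $\Mod(S_g)$ with infinite image is either injective or has a kernel that is not of type $\F_{4g-5}$. This covers at once all terms of the Johnson filtration, the power subgroups of infinite index, and the kernels of the quantum representations with infinite image. A small part of the method also gives:

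\begin{main:out}
Let $n\ge3$. A normal subgroup of $\Out(F_n)$ of type $\FP_{2n-3}$ over some field is finite or has finite index.
\end{main:out}

As far as we know, the last two statements had only been proved for particular subgroups. Akita showed that the Torelli group has infinite dimensional rational homology for $g\ge7$ \cite{akita01}. Bestvina, Bux and Margalit showed that its top homology is not finitely generated \cite{bbm10}, and did the same for the Torelli subgroup of $\Out(F_n)$ \cite{bbm07}. Gaifullin treated the Johnson kernel \cite{gaifullin22}. For those subgroups these results say more than ours, since they exhibit infinitely generated homology. There is little hope of going through normal subgroups one by one, as they are extremely varied \cite{clay21}. Nor is there a uniform obstruction in low degrees: the terms of the Johnson filtration are finitely generated in large genus \cite{church22}, and so is the homology of the Torelli group in a stable range \cite{gaifullin26}. The general precedents are Schreier's theorem on normal subgroups of free groups and Bieri's work on groups of dimension two \cite{bieri76}. In algebraic geometry, Theorem~\ref{thrm:closed} has a counterpart in the theorem of Gibney, Keel and Morrison that $\ol{\mathcal{M}}_g$ has no non-trivial fibrations \cite{gibney02}.

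Our starting point is Fel'dman's theorem \cite{feldman71} that dimension is additive in an extension whose kernel $K$ has good finiteness properties. In genus zero, the Dehn twists about a pants decomposition generate a subgroup of full dimension, so $K$ must meet all these subgroups in the same rank. This forces $K$ to be ``all or nothing'' on each four-holed sphere, and we show that the resulting pattern is that of a forgetful map. (Four-holed spheres play the role that F-curves play in \cite{gibney02}.) In higher genus the abelian subgroups are too small for this. There we use Smith theory to pass to centralizers of involutions. The hyperelliptic involution brings us to genus zero, and we then raise the genus of the quotient surface one step at a time.

Section~\ref{sec:dim} contains the general facts about dimension, and Section~\ref{sec:mcg} those about mapping class groups. The pattern of four-holed spheres is determined in Section~\ref{sec:partitions}. The three theorems are proved in Section~\ref{sec:results}.

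\section{Finiteness and dimension}\label{sec:dim}

Fix a field $\kk$. A group is of \emph{type $\FP_m$} if the trivial module $\kk$ has a projective resolution that is finitely generated in degrees at most $m$. It is of \emph{type $\FP$} if there is a finite resolution by finitely generated projectives. We write $\cd$ for cohomological dimension over $\kk$. Type $\F_m$ implies type $\FP_m$, type $\FP_1$ is finite generation, and type $\FP_m$ is a commensurability invariant. A group of type $\FP_d$ with $\cd\le d$ is of type $\FP$. General references are \cite{bieri81,brown82}.

\begin{cit}\cite[Proposition~2.7]{bieri81}\label{cit:ext}
Let $K$ be a normal subgroup of $H$ of type $\FP_\infty$. Then $H$ is of type $\FP_m$ if and only if $H/K$ is.
\end{cit}

Our quotients may have torsion, so we need a substitute for $\cd$. For $Q$ of type $\FP_\infty$ put
$$\dim Q=\sup\{i\mid H^i(Q;\kk Q)\ne0\}\text{.}$$
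This is unchanged on passing to a subgroup of finite index, and it equals $\cd Q$ if $Q$ is of type $\FP$. We have $\dim Q=0$ if and only if $Q$ is finite. The following is a form of Fel'dman's theorem \cite{feldman71}; see also \cite{bieri76}.

\begin{lemma}[Additivity]\label{lem:add}
Let $1\to K\to H\to Q\to1$ be exact, with $K$ and $H$ of type $\FP$. Then $Q$ is of type $\FP_\infty$, the groups $H^i(Q;\kk Q)$ are not all zero, and $\cd H=\cd K+\dim Q$.
\end{lemma}

\begin{proof}
The first claim is Citation~\ref{cit:ext}. Let $F_*$ be a projective resolution of $\kk$ over $\kk H$. The hypercohomology of $Q$ with coefficients in the complex $\Hom_K(F_*,\kk H)$ is $H^*(H;\kk H)$. The cohomology modules of this complex are the $H^j(K;\kk H)$. Such a module is a direct sum of copies of $H^j(K;\kk K)$ that are permuted simply transitively by $Q$, so it is a free $\kk Q$-module. Hence the complex is quasi-isomorphic to the direct sum of its cohomology modules, and
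$$H^m(H;\kk H)\cong\bigoplus_{i+j=m}H^i(Q;\kk Q)\otimes H^j(K;\kk K)\text{.}$$
Now compare the top non-zero degrees.
\end{proof}

\begin{corollary}\label{cor:rank}
Let $G$ be of type $\FP$ with $\cd G=d$, and let $K$ be a normal subgroup of type $\FP$ with $\cd K=p$. Denote images in $G/K$ by bars.
\begin{enumerate}
\item If $H\le G$ and $\ol H$ is of type $\FP_\infty$, then $KH$ is of type $\FP$ and $p+\dim\ol H=\cd KH\le d$.
\item If $A\le G$ is isomorphic to $\Z^d$, then $\rk(A\cap K)=p$ and $\rk\ol A=d-p$.
\end{enumerate}
\end{corollary}

\begin{proof}
The first part follows from Citation~\ref{cit:ext} and Lemma~\ref{lem:add}. For the second, $\rk(A\cap K)\le p$ and $\rk\ol A\le d-p$, and the two ranks add up to $d$.
\end{proof}

The next lemma should be compared with the work of Margolis on almost normal subgroups \cite{margolis21}.

\begin{lemma}[Full dimension]\label{lem:comm}
Let $\cd G=d\ge1$, and let $N\le G$ be of type $\FP$ with $\cd N=d$. Then $N$ has finite index in its commensurator in $G$.
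\end{lemma}

\begin{proof}
Choose a free resolution $F_*$ of $\kk$ over $\kk G$ of length $d$, and a basis of $F_d$. Let $V=\kk^N\otimes_{\kk N}\kk G$, the right $\kk G$-module of functions $G\to\kk$ supported on finitely many cosets $Ng$. Let $Z$ be the space of $d$-cycles in $V\otimes_GF_*=\kk^N\otimes_NF_*$. There are no boundaries in degree $d$, so
$$Z=H_d(N;\kk^N)\cong\Hom_\kk(H^d(N;\kk N),\kk)\ne0\text{.}$$
The coordinates of an element of $Z$ are functions on $G$. Let $X\subseteq G$ be the union of the supports of all coordinates of all elements of $Z$. It is non-empty.

Choose a resolution $P_*$ by finitely generated projective $\kk N$-modules and a chain homotopy equivalence $P_*\to F_*$ over $\kk N$. Every element of $Z$ lies in the image of $\kk^N\otimes_NP_d$, again because there are no boundaries. Since $P_d$ is finitely generated, $X$ is covered by finitely many cosets $Ng$.

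The commensurator $C$ of $N$ acts on $V$ by left translation, commuting with the right action of $G$. So it preserves $Z$ and $X$. For $x\in X$ the set $Cx$ is therefore covered by finitely many cosets $Ng$.
\end{proof}

\begin{lemma}[Codimension one]\label{lem:codim_one}
Let $\kk=\Ftwo$. If $G$ and its normal subgroup $K$ are of type $\FP$ and $\cd K\ge\cd G-1$, then $G/K$ is virtually free (possibly finite).
\end{lemma}

\begin{proof}
The group $G/K$ is of type $\FP_2$ over $\Ftwo$. By Dunwoody's accessibility theorem \cite{dunwoody85} it is the fundamental group of a finite graph of groups with finite edge groups, in which each vertex group $V$ has at most one end. Thus $H^1(V;\kk V)=0$. Also $V$ is of type $\FP_\infty$ \cite[Proposition~2.13]{bieri81}, so $\dim V\in\{0,1\}$ by Corollary~\ref{cor:rank}. Hence $\dim V=0$ and $V$ is finite.
\end{proof}

We use this together with two standard facts about trees.

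\begin{cit}\label{cit:trees}
\begin{enumerate}
\item A torsion-free group with $\cd\le1$ is free \cite{dunwoody79}.
\item If a virtually free group is generated by finitely many elements, any two of which generate a finite group, then it is finite. (It acts on a tree with finite vertex stabilizers, and has a fixed point by \cite[Section~I.6.5]{serre80}.)
\end{enumerate}
\end{cit}

\section{Mapping class groups}\label{sec:mcg}

Let $\Sigma$ be an orientable surface of genus $h$ with $n$ punctures and negative Euler characteristic. Its \emph{complexity} $\xi(\Sigma)=3h-3+n$ is the number of curves in a pants decomposition. We extend $\xi$ additively to disconnected surfaces. We write $T_c$ for the Dehn twist about a curve $c$, and $S_g$ for the closed surface of genus $g$. Standard facts that we use without comment are in \cite{farb12}.

\begin{cit}\cite{harer86}\label{cit:harer}
A torsion-free subgroup of finite index in $\Mod(\Sigma)$ is of type $\FP$. Over any field its cohomological dimension is $n-3$ if $h=0$, is $4h-4+n$ if $h,n\ge1$, and is $4h-5$ if $n=0$.
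\end{cit}

Replacing a puncture by a boundary component raises the dimension by one. In particular, for a surface $U$ of genus $h\ge1$ with one boundary component and no punctures, $\dim\Mod(U)=4h-2$.

\begin{cit}\cite{birman83,ivanov92}\label{cit:blm}
Solvable subgroups of $\Mod(\Sigma)$ are virtually abelian of rank at most $\xi(\Sigma)$. There is a torsion-free normal subgroup $\Mod_0(\Sigma)$ of finite index with the following property. For each abelian $A\le\Mod_0(\Sigma)$, with centralizer $C$ in $\Mod_0(\Sigma)$, there is a multicurve $\sigma$ such that $C$ preserves each curve of $\sigma$ and each component of $\Sigma\setminus\sigma$. On each component, either $A$ acts trivially, or $C$ acts through a cyclic group generated by a pseudo-Anosov element.
\end{cit}

\begin{cit}\label{cit:hm}
Let $F$ be a finitely generated non-abelian free group and $A\le\Out(F)$ a finitely generated abelian group. If no finite index subgroup of $A$ fixes the conjugacy class of a non-trivial proper free factor, then $A$ is infinite and virtually cyclic.
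\end{cit}

Indeed, such an $A$ contains a fully irreducible element by \cite[Theorem~A]{handel20}, and the centralizer of that element is virtually cyclic by \cite{bestvina97}.

\begin{proposition}[Free subgroups]\label{prop:free}
Let $K\le\Mod(\Sigma)$ be a non-trivial finitely generated free group, normalized by a free abelian group $A\le\Mod(\Sigma)$ of rank $\xi=\xi(\Sigma)$. Then $K\cap A\ne1$.
\end{proposition}

\begin{proof}
Suppose $K\cap A=1$. Passing to subgroups of finite index, assume $K,A\le\Mod_0(\Sigma)$. Let $F$ be a non-trivial free factor of $K$, of least rank, whose conjugacy class is fixed by a finite index subgroup of $A$. Replace $A$ by that subgroup. Let $E$ be the normalizer of $F$ in $KA$. Non-trivial free factors are self-normalizing, so $E/F\cong A$. If $F$ were cyclic, $E$ would be polycyclic of Hirsch length $\xi+1$, contrary to Citation~\ref{cit:blm}. So $F$ is non-abelian, and by Citation~\ref{cit:hm} the image of $A$ in $\Out(F)$ has rank one.

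The centralizer $A_0$ of $F$ in $E$ maps isomorphically onto the kernel of $A\to\Out(F)$. So it is free abelian of rank $\xi-1$. It is central in $E$, since $[E,A_0]\le F\cap A_0=1$. Choose $e\in E$ of infinite order in $\Out(F)$ and put $B=\langle F,e\rangle\cong F\rtimes\Z$. Then $B$ centralizes $A_0$, and $B\cap A_0=1$.

Apply Citation~\ref{cit:blm} to $A_0$, obtaining $C$ and $\sigma$. Let $Y$ be the union of the components of $\Sigma\setminus\sigma$ on which $A_0$ acts trivially, and let $s$ be the number of other components. The kernel $C_0$ of $C\to\Mod(Y)$ contains $A_0$, and is polycyclic of Hirsch length at most $|\sigma|+s\le\xi-\xi(Y)$. As $C$ contains $F$, we have $\xi(Y)\ge1$. Hence $\xi(Y)=1$, and $A_0$ has finite index in $C_0$. So $B$ embeds in $\Mod(Y)$, which is virtually free. But $B$ has an infinite, finitely generated normal subgroup of infinite index, a contradiction.
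\end{proof}

The last result of this section is the Smith theory we need. The argument is that of Brown's computation of Farrell cohomology \cite[Chapter~X]{brown82}; compare \cite{hamilton11}.

\begin{proposition}[Centralizers]\label{prop:smith}
Let $\kk=\Ftwo$ and $g\ge3$. Let $K\le\Mod(S_g)$ be torsion-free, of type $\FP_\infty$, and normalized by an involution $\tau$. Then the centralizer $C=C_K(\tau)$ is of type $\FP_\infty$.
\end{proposition}

\begin{proof}
The group $E=K\langle\tau\rangle$ is of type $\FP_\infty$. It acts smoothly and properly on Teichm\"uller space $\teich$, with stabilizers of order at most two. So the singular set $\teich^{s}$ is the disjoint union of the fixed sets of the involutions in $E$. Each of these is the Teichm\"uller space of an orbifold, and hence is contractible. The action is free off $\teich^{s}$. Thus for $i>\dim\teich$, and naturally in the $\kk E$-module $M$,
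$$H^i(E;M)\cong H^i_E(\teich^{s};M)\cong\prod_{\tau'}H^i(C_E(\tau');M)\text{,}$$
where $\tau'$ runs through the conjugacy classes of involutions in $E$.

We have $C_E(\tau)=C\times\langle\tau\rangle$. Let $V$ be a $\kk C$-module, let $\tau$ act on it trivially, and let $M$ be the induced $\kk E$-module. As a $C_E(\tau)$-module, $V$ is naturally a direct summand of $M$. Also
$$H^i(C\times\langle\tau\rangle;V)\cong\bigoplus_{j\le i}H^j(C;V)\text{,}$$
since $\kk$ has characteristic two. So each functor $H^j(C;-)$ is a direct summand of a functor $V\mapsto H^i(E;M)$, which commutes with direct limits. Hence $H^j(C;-)$ commutes with direct limits for every $j$, and this characterizes type $\FP_\infty$ \cite[Theorem~1.3]{bieri81}.
\end{proof}

\section{Live and dead partitions}\label{sec:partitions}

In this section $S$ is a sphere with a set $\Omega$ of at least four punctures, $\Gamma=\PMod(S)$, and $d=|\Omega|-3=\cd\Gamma$. We fix a normal subgroup $K\le\Gamma$ of type $\FP$, and put $p=\cd K$ and $q=d-p$. Bars denote images in $\Gamma/K$.

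For a multicurve $\sigma$, let $\Gamma_\sigma$ be its stabilizer. Let $A_\sigma$ be the central subgroup of $\Gamma_\sigma$ generated by the twists about the curves of $\sigma$, and put $r(\sigma)=\rk\ol{A_\sigma}$. By Corollary~\ref{cor:rank},
\begin{equation}\label{eq:rank}
r(\sigma)=q\quad\text{for every pants decomposition }\sigma\text{.}
\end{equation}

Let $\Pi$ be a partition of $\Omega$ into $m\ge4$ blocks. Enclose the blocks of size at least two in disjoint discs, and let $Y$ be the complement of these discs. It is a sphere with one hole (a boundary curve or a puncture) for each block, and $\Pi$ determines it up to the action of $\Gamma$. A \emph{frame} for $\Pi$ is a multicurve $\sigma$ consisting of $\partial Y$ and a pants decomposition of each disc. The quotient $\Gamma_\sigma/A_\sigma$ is the pure mapping class group $\PMod(Y)$ of a sphere with $m$ punctures.

A partition with four blocks is a \emph{$4$-partition}, and we call its blocks \emph{parts}. In this case $\PMod(Y)$ is free of rank two.

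\begin{definition}
A $4$-partition with frame $\sigma$ is \emph{live} if $K\cap\Gamma_\sigma\le A_\sigma$, and \emph{dead} otherwise.
\end{definition}

This does not depend on the frame. Indeed, suppose some element of $K\cap\Gamma_\sigma$ is non-trivial in $\PMod(Y)$. Its commutator with a suitable element supported in $Y$ is an element of $K$ that is supported in $Y$ and non-trivial in $\PMod(Y)$. This element lies in the stabilizer of any frame containing $\partial Y$. The choice of $Y$ does not matter because $K$ is normal.

\begin{lemma}[Four blocks]\label{lem:four}
Let $\sigma$ be a frame for a $4$-partition. If the partition is live then $r(\sigma)=q-1$. If it is dead then $r(\sigma)=q$, and $\ol{A_\sigma}$ has finite index in $\ol{\Gamma_\sigma}$.
\end{lemma}

\begin{proof}
In the live case, adding a curve of $Y$ to $\sigma$ raises $r$ by one, and we apply~\eqref{eq:rank}. In the dead case take $x\in(K\cap\Gamma_\sigma)\setminus A_\sigma$. Then $\langle x,A_\sigma\rangle\cong\Z^d$ has the same image as $A_\sigma$, so $r(\sigma)=q$ by Corollary~\ref{cor:rank}. Thus $KA_\sigma$ is of type $\FP$ and has dimension $d$. It is normalized by $\Gamma_\sigma$, so Lemma~\ref{lem:comm} gives the last claim.
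\end{proof}

Now let $\Pi$ have five blocks. Define a graph $\gr(\Pi)$ with the blocks as vertices, joining two blocks if merging them gives a live partition. A \emph{star} with \emph{center} $x$ is the graph consisting of the four edges at $x$. Every essential curve in $Y$ cuts off two holes, and we call this pair its \emph{type}.

\begin{lemma}[Five blocks]\label{lem:five}
The graph $\gr(\Pi)$ has no edges, is complete, or is a star. Suppose it is a star with center $x$, and let $\sigma$ be a frame. If $c,c'$ are disjoint, distinct curves in $Y$ whose types do not contain $x$, then in $Q_Y=\ol{\Gamma_\sigma}/\ol{A_\sigma}$ the element $T_c$ has infinite order and $T_{c'}^{-1}T_c$ has finite order.
\end{lemma}

\begin{proof}
If $c\subset Y$ has type $xy$, then $\sigma\cup c$ is a frame for the partition in which $x$ and $y$ are merged. So $xy$ is an edge if and only if $r(\sigma\cup c)=q-1$. By~\eqref{eq:rank}, the graph has no edges if $r(\sigma)=q$, and is complete if $r(\sigma)=q-2$.

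Assume $r(\sigma)=q-1$. Then $xy$ is an edge if and only if $T_c$ has finite order in $Q_Y$. Twists about two disjoint curves generate a subgroup of rank one in $Q_Y$. So two disjoint pairs are never both edges, and if neither is an edge then the two twists have a common non-trivial power in $Q_Y$.

Number the blocks $1,\dots,5$ and suppose $12$ is an edge. Arrange the holes in this cyclic order, and let $T_{ij}$ be the twist about the standard curve around consecutive holes $i,j$. In the list $34,15,23,45$, neighboring pairs are disjoint, and $34$ and $45$ are not edges. If neither $15$ nor $23$ were an edge, we would get $T_{34}^a=T_{45}^b$ in $Q_Y$ with $a,b\ne0$. This is impossible, since the partition merging $1$ and $2$ is live and $T_{34},T_{45}$ freely generate the pure mapping class group of its four-holed sphere. So exactly one of $15,23$ is an edge. We may permute $3,4,5$, so exactly one of $1x,2y$ is an edge whenever $x,y\in\{3,4,5\}$ are distinct. Hence either all the $1x$ are edges or all the $2y$ are. The graph thus contains a star. It equals that star, because any other pair is disjoint from one of its edges.

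For the last claim, say the center is $1$, and $c,c'$ have types $23,45$. Since $23$ is not an edge, $T_c$ has infinite order in $Q_Y$. By Lemma~\ref{lem:four}, the central subgroup $\langle T_c\rangle$ has finite index in the image of $\Gamma_{\sigma\cup c}$ in $Q_Y$. By Schur's theorem that image has finite commutator subgroup, so its torsion elements form a subgroup. The lantern relation in the four-holed sphere with holes $c,1,4,5$ writes $T_{c'}^{-1}T_c$ in $Q_Y$ as a product of two twists of types $14$ and $15$. Both have finite order.
\end{proof}

We will use the following consequences constantly. If $\gr(\Pi)$ has two disjoint edges, it is complete. If it has an edge $xy$, it contains all edges at $x$ or all edges at $y$. If it has two edges at $x$, it contains all edges at $x$.

Call a partition $\Pi$ \emph{regular} if there is a set $R_\Pi$ of its blocks such that a $4$-partition coarsening $\Pi$ is live if and only if each of its parts contains a block from $R_\Pi$. We can and do take $R_\Pi$ to be the set of blocks that occur as a part of some live coarsening. Partitions with four or five blocks are regular, by Lemma~\ref{lem:five}.

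\begin{lemma}[Six blocks]\label{lem:six}
Every partition with six blocks is regular.
\end{lemma}

\begin{proof}
Number the blocks $1,\dots,6$. Write $\gr_{xy}$ for the graph of the partition in which $x$ and $y$ are merged, and write $4$-partitions in the form $(12|3|4|56)$. We may assume that some coarsening is live.

\smallskip
\emph{Case 1: some $\gr_{xy}$ is complete.} Say $\gr_{56}$ is. For $\{a,b,c,e\}=\{1,2,3,4\}$, the graph $\gr_{ab}$ has the edge $56$. Swapping $5$ and $6$ if necessary, $\gr_{12}$ contains all edges at $6$.

If $\gr_{ab}$ contains all edges at $6$, then $(ab|c6|e|5)$ is live. So is $(a|b|e|c56)$. These are disjoint edges of $\gr_{c6}$, so $\gr_{c6}$ is complete. Conversely, if $\gr_{c6}$ is complete then $\gr_{ab}$ has the edges $c6$ and $56$, and so contains all edges at $6$. Starting from $\gr_{12}$, these two implications show that $\gr_{x6}$ is complete for every $x$.

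Hence for $a,b\le5$ the graph $\gr_{ab}$ is complete or is the star at $6$. If $\{a,b,c,e,f\}=\{1,\dots,5\}$, then $\gr_{ab}$ is complete if and only if $(ab|ce|f|6)$ is live, which holds if and only if $\gr_{ce}$ is complete. The disjointness graph on pairs in $\{1,\dots,5\}$ is connected. So either all these graphs are complete and $R_\Pi=\{1,\dots,6\}$, or all are stars at $6$ and $R_\Pi=\{1,\dots,5\}$.

\smallskip
\emph{Case 2: no $\gr_{xy}$ is complete.} If $(12|34|5|6)$ is live, then $\gr_{12}$ is a star at $3$ or $4$, so $(123|4|5|6)$ or $(124|3|5|6)$ is live. After renumbering we may therefore assume that $(1|2|3|456)$ is live. For $\{x,y,z\}=\{4,5,6\}$, the graph $\gr_{yz}$ is a star at $x$ or at $yz$. Call $x$ \emph{heavy} in the second case. We claim that exactly one of $4,5,6$ is heavy.

Suppose none is. Then $\gr_{56}$ is the star at $4$, so $(14|2|3|56)$ is live. Thus $\gr_{14}$ is a star at $5$ or $6$, say at $5$, and $(145|2|3|6)$ is live. This is an edge of $\gr_{45}$ missing its center $6$, a contradiction.

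Suppose $4$ and $5$ are both heavy, and let $\{a,b,c\}=\{1,2,3\}$. Then $(a56|b|c|4)$ and $(a46|b|c|5)$ are live, so $\gr_{a6}$ is the star at $a6$. Hence $(ab6|c|4|5)$ is live, and $\gr_{ab}$ is a star at $ab$ or $6$. If the center were $6$ then $(ab|c|4|56)$ would be live, although $\gr_{56}$ is the star at $56$. So the center is $ab$. In particular $(134|2|5|6)$ and $(234|1|5|6)$ are live, so $\gr_{34}$ is the star at $34$. Thus each of $\gr_{12},\gr_{34},\gr_{56}$ is the star at its merged block.

Let $\sigma$ be a frame for $\Pi$, and let $c_1,c_2,c_3$ be disjoint curves enclosing $12$, $34$ and $56$. Let $t_i$ be the class of $T_{c_i}$ in $(\ol{A_{\sigma\cup c_1\cup c_2\cup c_3}}/\ol{A_\sigma})\otimes\Q$. Lemma~\ref{lem:five}, applied to the frame $\sigma\cup c_l$, gives
$$t_i\notin\Q t_l\quad\text{and}\quad t_i-t_j\in\Q t_l\qquad\text{whenever }\{i,j,l\}=\{1,2,3\}\text{.}$$
So the $t_i$ are pairwise independent. Comparing $t_1-t_2\in\Q t_3$ with $t_1-t_3\in\Q t_2$ gives $t_1=t_2+t_3$. By symmetry $t_2=t_1+t_3$, so $t_3=0$, a contradiction. This proves the claim.

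Say $4$ is the heavy one. Then $\gr_{56}$, $\gr_{45}$ and $\gr_{46}$ are the stars at $56$, $6$ and $5$. For $\{a,b,c\}=\{1,2,3\}$, the partitions $(a56|b|c|4)$ and $(a5|b|c|46)$ are live, so $\gr_{a5}$ is the star at $6$. Likewise $\gr_{a6}$ is the star at $5$. So a $4$-partition in which $5$ or $6$ is merged with another block is live if and only if it separates $1,2,3,4$. Any other $4$-partition corresponds to a pair of vertices, different from $5$ and $6$, in some $\gr_{ab}$ with $a,b\le4$. If it were live, the center of $\gr_{ab}$ would be joined to $5$. This would give a live partition in which $5$ is merged with another block and $a,b$ are not separated, which we have just excluded. Hence $R_\Pi=\{1,2,3,4\}$.
\end{proof}

\begin{remark}
The second assertion of Lemma~\ref{lem:five} is really needed here. If $|\Omega|$ is even, declare a $4$-partition live when all its parts have odd size. Then every graph $\gr(\Pi)$ is a star or has no edges, but a partition into six odd blocks is not regular.
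\end{remark}

\begin{proposition}\label{prop:pattern}
There is a set $R\subseteq\Omega$ such that a $4$-partition is live if and only if each of its parts meets $R$.
\end{proposition}

\begin{proof}
If no $4$-partition is live, take $R=\emptyset$. For a live $W$ and $z\in\Omega$, let $W_z$ be obtained from $W$ by making $\{z\}$ a block. Put $R(W)=\{z\mid\{z\}\in R_{W_z}\}$. If $\Pi$ refines $W_z$ and has at most six blocks, then
\begin{equation}\label{eq:local}
z\in R(W)\iff\{z\}\in R_\Pi\text{.}
\end{equation}
The forward implication is clear. For the converse, the three parts of $W$ not containing $z$ each contain a block of $R_\Pi$. So by regularity, a coarsening of $W_z$ that keeps them apart and has $\{z\}$ as a part is live.

A \emph{move} transfers one puncture $y$ from one part to another. We make three observations.

(a) \emph{If live partitions $W$ and $W'$ differ by a move of $y$, then $R(W)=R(W')$.} For $z\in\Omega$, apply~\eqref{eq:local} to $W$ and to $W'$, with $\Pi$ obtained from $W$ by making $\{y\}$ and $\{z\}$ blocks.

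(b) \emph{Let $W$ be live. If $y\notin R(W)$, or if the part of $y$ contains another puncture $z\in R(W)$, then every move of $y$ gives a live partition.} In the first case $\gr(W_y)$ is the star at $\{y\}$. In the second case let $\Pi$ be as in (a). Then $R_\Pi$ contains $\{z\}$ and the three other parts of $W$.

(c) \emph{Each part of a live $W$ meets $R(W)$.} Otherwise (a) and (b) let us shrink that part to a single puncture $y\notin R(W)$. But a puncture forming a part of a live partition $W'$ lies in $R(W')$.

Say that a four-element set is a \emph{transversal} of a $4$-partition if it meets every part. Any two four-element subsets of $\Omega$ are transversals of a common $4$-partition. By (a) and (b), if $W$ is live and $X\subseteq R(W)$ is a transversal of $W$, then every $W''$ with transversal $X$ is live and has $R(W'')=R(W)$: move the punctures outside $X$ one at a time.

Now fix a live $W$, put $R=R(W)$, and use (c) to choose a transversal $X\subseteq R$. Let $W'$ be another $4$-partition, with a transversal $X'$, and let $W''$ have both $X$ and $X'$ as transversals. Then $W''$ is live and $R(W'')=R$. If every part of $W'$ meets $R$, we can choose $X'\subseteq R$, and so $W'$ is live. If $W'$ is live, we can choose $X'\subseteq R(W')$. Then $R(W')=R(W'')=R$, and every part of $W'$ meets $R$.
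\end{proof}

\section{Main results}\label{sec:results}

\subsection{Pure braid groups}

Let $S$ be a sphere with puncture set $\Omega$, where $|\Omega|\ge3$, and let $L_R\le\PMod(S)$ be as in the introduction. By the Birman exact sequence, $L_R$ is an iterated extension of finitely generated non-abelian free groups. So it has a finite classifying space with non-zero Euler characteristic.

\begin{theorem}\label{thrm:sphere}
Every normal subgroup $K$ of $\Gamma=\PMod(S)$ of type $\FP$ is commensurable with $L_R$ for some $R\subseteq\Omega$ with $|R|\ge3$.
\end{theorem}

\begin{proof}
We induct on $|\Omega|$. If $K$ is trivial, take $R=\Omega$. Otherwise $|\Omega|\ge4$ and $p\ge1$, in the notation of Section~\ref{sec:partitions}. Since $q<d$, some curve can be removed from a pants decomposition without lowering $r$. So by Lemma~\ref{lem:four} there is a dead partition. By Proposition~\ref{prop:pattern} there is then a puncture $x$ such that every $4$-partition with $\{x\}$ as a part is dead.

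Let $S'$ be $S$ with $x$ filled in, and let $L\cong\pi_1(S')$ be the kernel of $\Gamma\to\PMod(S')$. We claim that $\ol L$ is virtually abelian. Fix a pants decomposition of $S'$ and embed its dual tree in $S'$. Moving $x$ along this tree into a pair of pants $V$ turns the decomposition into a multicurve $\sigma_V$ on $S$. This multicurve is a frame for a $4$-partition with $\{x\}$ as a part. The stabilizer $\Gamma_{\sigma_V}$ contains the subgroup $\pi_1(V)$ of $L$, and these subgroups generate $L$ by van Kampen's theorem.

By Lemma~\ref{lem:four}, $\ol{A_{\sigma_V}}$ has finite index in $\ol{\Gamma_{\sigma_V}}$, and $K\Gamma_{\sigma_V}$ is of type $\FP$ and has dimension $d$. If $V$ and $V'$ are adjacent, then $\sigma_V\cup\sigma_{V'}$ is a pants decomposition of $S$. The image of its twist group has finite index in both $\ol{\Gamma_{\sigma_V}}$ and $\ol{\Gamma_{\sigma_{V'}}}$. So the groups $K\Gamma_{\sigma_V}$ are all commensurable, and $L$ commensurates them. By Lemma~\ref{lem:comm}, a finite index subgroup of $\ol L$ lies in $\ol{A_{\sigma_V}}$. This proves the claim.

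It follows from Citation~\ref{cit:ext} that $KL$ is of type $\FP$, and so is the normal subgroup $KL/L$ of $\PMod(S')$. By induction, $KL$ is commensurable with $L_R$ for some $R\subseteq\Omega\setminus\{x\}$. It remains to see that $KL/K=\ol L$ is finite. If not, some finite index subgroup $M$ of $KL\cap L_R$ maps onto $\Z$ with kernel an extension of $K\cap M$ by a finitely generated abelian group. This kernel is of type $\FP$, so its homology over $\kk$ is finite dimensional. The Wang sequence then shows that $M$ has Euler characteristic zero. This is impossible for a finite index subgroup of $L_R$.
\end{proof}

\begin{theorem}\label{thrm:braid}
Let $n\ge3$ and let $K$ be a normal subgroup of $P_n$. The following are equivalent.
\begin{enumerate}
\item $K$ is of type $\F_\infty$.
\item $K$ is of type $\FP_{n-2}$ over some field.
\item The image of $K$ in $P_n/Z(P_n)$ is commensurable with $L_R$ for some $R$.
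\end{enumerate}
\end{theorem}

\begin{proof}
Clearly (1) implies (2). The group $K$ is an extension of its image $K'$ in $P_n/Z(P_n)$ by a cyclic group, so (3) implies (1). If (2) holds, $K'$ is of type $\FP_{n-2}$ by Citation~\ref{cit:ext}. Since $\cd P_n/Z(P_n)=n-2$, it is of type $\FP$, and Theorem~\ref{thrm:sphere} applies.
\end{proof}

\begin{corollary}\label{cor:symmetric}
A subgroup of type $\FP$ that is normal in the full mapping class group $\Mod(S)$ of a punctured sphere is finite or has finite index.
\end{corollary}

\begin{proof}
Its intersection with $\PMod(S)$ is commensurable with some $L_R$, and by normality with $L_{R'}$ for every $R'$ with $|R'|=|R|$. Suppose $4\le|R|<|\Omega|$, and choose such an $R'$ containing a puncture $y\notin R$. The point-pushing subgroup of $y$ lies in $L_R$ but has infinite image in $\PMod(S)/L_{R'}$, a contradiction. So $|R|=3$ or $R=\Omega$.
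\end{proof}

\subsection{Closed surfaces}

In this subsection $\kk=\Ftwo$ and $g\ge3$. Let $G$ be the level three congruence subgroup of $\Mod(S_g)$, which is torsion-free, normal and of finite index. Fix a subgroup $K\le G$ of type $\FP$ that is normal in $\Mod(S_g)$.

For $0\le h\le\lfloor g/2\rfloor$ let $\tau_h$ be an orientation preserving involution of $S_g$ whose quotient $O_h$ has genus $h$. It has $n_h=2g+2-4h\ge2$ fixed points, and it is unique up to conjugacy. We regard the branch points as punctures of $O_h$. For $h\ge1$, the standard model shows that $O_h$ is the union of a disc containing all the punctures and a genus $h$ subsurface $U$ whose preimage consists of two copies $U_1,U_2$ of $U$.

By Birman and Hilden \cite{birman73}, the centralizer $C(\tau_h)$ in $\Mod(S_g)$ maps onto a finite index subgroup of $\Mod(O_h)$ with kernel $\langle\tau_h\rangle$. For $h=0$ this map is surjective. Put
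$$G_h=G\cap C(\tau_h)\qquad\text{and}\qquad K_h=K\cap C(\tau_h)\text{.}$$
Then $G_h$ embeds with finite index in $\Mod(O_h)$, and $K_h$ is of type $\FP$ by Proposition~\ref{prop:smith}. Call $h$ \emph{small} if $K_h=1$, and \emph{large} if $K_h$ has finite index in $G_h$. Since $K$ is normal, neither property depends on the choice of $\tau_h$ in its conjugacy class. Corollary~\ref{cor:symmetric} gives:

\begin{observation}\label{obs:base}
The integer $0$ is small or large.\qed
\end{observation}

The next lemma is what lets us pass from $h$ to $h+1$.

\begin{lemma}[Overlap]\label{lem:overlap}
Let $0\le h<\lfloor g/2\rfloor$. We can choose $\tau_h$ and $\tau_{h+1}$ so that $G_h\cap G_{h+1}$ contains a subgroup $H$ of type $\FP$ with $\cd H\ge\cd G_{h+1}-1$. Moreover $H$ contains a free abelian group of rank $\xi(O_{h+1})$.
\end{lemma}

\begin{proof}
Write $\tau=\tau_{h+1}$, $O=O_{h+1}$ and $n=n_{h+1}$, so that $\cd G_{h+1}=4h+n$. Choose a non-separating curve $a\subset O$ with connected preimage $\tilde a$. One exists, since sliding a curve over a branch point changes its monodromy. Choose a one-holed torus $T\supset a$ without punctures. Its preimage $\widetilde T$ has genus one and two boundary components, which $\tau$ swaps, and $\tilde a$ is non-separating in $\widetilde T$.

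The surface $\widetilde T$ is also the double cover of a disc branched at four points. That covering involution swaps the boundary components and preserves a non-separating curve. After conjugating it, we may assume that it preserves $\tilde a$ and agrees with $\tau$ on $\partial\widetilde T$. Extend it by $\tau$ outside $\widetilde T$. The result is an involution of $S_g$ with $n+4=n_h$ fixed points, which we take as $\tau_h$.

A finite index subgroup of $\Mod(O\setminus T)$ lifts to homeomorphisms that are supported outside $\widetilde T$ and commute with $\tau$. They also commute with $\tau_h$. The element $T_a^2$ lifts to $T_{\tilde a}$, which commutes with both involutions. Let $H$ be the intersection of $G$ with the group generated by these lifts. It embeds with finite index in $\Mod(O\setminus T)\times\langle T_a\rangle$, so it contains a free abelian group of rank $\xi(O)$. The surface $O\setminus T$ has genus $h$, one boundary component and $n$ punctures. So $\cd H=4h+n-1$ if $h\ge1$, and $\cd H=n$ if $h=0$.
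\end{proof}

\begin{proposition}\label{prop:small}
If $0$ is small then $K=1$.
\end{proposition}

\begin{proof}
Suppose $h<\lfloor g/2\rfloor$ is small, and take $H$ from Lemma~\ref{lem:overlap}. Then $K_{h+1}\cap H\le K_h=1$. Corollary~\ref{cor:rank}, applied in $G_{h+1}$, gives $\cd K_{h+1}\le1$. So $K_{h+1}$ is a finitely generated free group, by Citation~\ref{cit:trees}. It is normalized by an abelian subgroup of $H$ of rank $\xi(O_{h+1})$, which it meets trivially. By Proposition~\ref{prop:free}, $h+1$ is small.

By induction $h=\lfloor g/2\rfloor$ is small. Put $\tau=\tau_h$. If $g$ is even then $\partial U_1$ and $\partial U_2$ are isotopic, and we let $\Lambda$ be the group generated by $\Mod(U_1)$ and $\Mod(U_2)$. If $g$ is odd then $n_h=4$. In that case let $T$ be the one-holed torus lying over a disc around three of the punctures of $O_h$, disjoint from $U$. Let $a\subset T$ be the curve lying over an arc between two of them. We then add $T_{\partial T}$ and $T_a$ to the generators of $\Lambda$. In both cases $\Lambda$ contains the twist group of a pants decomposition of $S_g$, and
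\begin{equation}\label{eq:lambda}
\cd(\Lambda\cap G)=\begin{cases}2(4h-2)-1=4g-5&\text{if $g$ is even,}\\ 2(4h-2)+2=4g-6&\text{if $g$ is odd.}\end{cases}
\end{equation}

We claim that $K\cap\Lambda=1$. If $f\in K\cap\Mod(U_i)$, then $f\cdot\tau f\tau$ lies in $K_h=1$. Its image in $\Mod(O_h)$ is the copy of $f$ in $\Mod(U)$, so $f=1$. Now let $z\in K\cap\Lambda$. Its commutators with $\Mod(U_i)$ lie in $K\cap\Mod(U_i)=1$. So after replacing $z$ by a power, it is a multitwist about $\partial U_1$, $\partial U_2$ and, if $g$ is odd, $\partial T$ and $a$. If $g$ is even then $z\in\Mod(U_1)$, so $z=1$. If $g$ is odd, the equation $z\cdot\tau z\tau=1$ shows that $\partial T$ and $a$ do not occur in $z$. Two disjoint separating curves are both preserved by some hyperelliptic involution, so $z$ lies in a conjugate of $K_0=1$. As $K$ is torsion-free, the claim follows.

By~\eqref{eq:lambda} and Corollary~\ref{cor:rank}, $\cd K\le1$. So $K$ is a finitely generated free group, and Proposition~\ref{prop:free} shows that it is trivial.
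\end{proof}

\begin{proposition}\label{prop:large}
If $0$ is large then $K$ has finite index in $\Mod(S_g)$.
\end{proposition}

\begin{proof}
Put $Q=\Mod(S_g)/K$. Any Dehn twist commutes with a hyperelliptic involution, and so does the mapping class group of any one-holed torus. So:
\begin{itemize}
\item[($*$)] every Dehn twist has finite order in $Q$, and twists about two curves meeting at most once generate a finite subgroup of $Q$.
\end{itemize}

Suppose $h<\lfloor g/2\rfloor$ is large, and take $H$ from Lemma~\ref{lem:overlap}. Then $K_{h+1}$ contains a finite index subgroup of $H$, so $\cd K_{h+1}\ge\cd G_{h+1}-1$. By Lemma~\ref{lem:codim_one}, the image of $C(\tau_{h+1})$ in $Q$ is virtually free.

Let $U\subset O_{h+1}$ be the standard subsurface of genus $h+1$, and let
$$D=\{f\cdot\tau_{h+1}f\tau_{h+1}\mid f\in\Mod(U_1)\}\le C(\tau_{h+1})\text{.}$$
The group $\Mod(U_1)$ is generated by finitely many twists about curves that pairwise meet at most once. Two of the corresponding generators of $D$ lie in the product of two commuting groups of the kind in ($*$). So $D$ has finite image in $Q$, by Citation~\ref{cit:trees}. Next, a pants decomposition of the punctured disc $O_{h+1}\setminus U$ has $n_{h+1}-2$ curves. The squares of the twists about them lift to multitwists commuting with $D$. Together with $D$ these generate a subgroup of $C(\tau_{h+1})$ with finite image in $Q$, whose dimension is
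$$(4(h+1)-2)+(n_{h+1}-2)=\cd G_{h+1}\text{.}$$
Thus $\cd K_{h+1}=\cd G_{h+1}$, and $h+1$ is large by Lemma~\ref{lem:add}.

By induction $h=\lfloor g/2\rfloor$ is large. So $f\cdot\tau_hf\tau_h\in K$ for all $f$ in a finite index subgroup of $\Mod(U_1)$. The image of such an $f$ in $Q$ equals the image of an element of $\Mod(U_2)$, and so it commutes with the image of $\Mod(U_1)$. The latter image therefore has center of finite index. It is generated by finitely many torsion elements, so it is finite by Schur's theorem. The same holds for $U_2$.

Hence the group $\Lambda$ from the previous proof has finite image in $Q$, and $\cd K\ge4g-6$ by~\eqref{eq:lambda}. By Lemma~\ref{lem:codim_one}, $Q$ is virtually free. Finally, $\Mod(S_g)$ is generated by finitely many twists about curves that pairwise meet at most once. So $Q$ is finite, by ($*$) and Citation~\ref{cit:trees}.
\end{proof}

\begin{theorem}\label{thrm:closed}
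Let $g\ge3$. A normal subgroup of $\Mod(S_g)$ of type $\FP_{4g-5}$ over $\Ftwo$ is trivial or has finite index. In particular this holds for normal subgroups of type $\F_\infty$.
\end{theorem}

\begin{proof}
Its intersection $K$ with $G$ is of type $\FP_{4g-5}$ and has $\cd K\le4g-5$, so it is of type $\FP$. By Observation~\ref{obs:base} and Propositions~\ref{prop:small} and~\ref{prop:large}, $K$ is trivial or has finite index. For $g\ge3$, the group $\Mod(S_g)$ has no non-trivial finite normal subgroup.
\end{proof}

\subsection{Outer automorphisms of free groups}

As in genus zero, $\Out(F_n)$ has abelian subgroups of full dimension. There is also enough symmetry to make the argument short.

\begin{theorem}\label{thrm:out}
Let $n\ge3$. A normal subgroup of $\Out(F_n)$ of type $\FP_{2n-3}$ over some field is finite or has finite index.
\end{theorem}

\begin{proof}
Let $G$ be a torsion-free normal subgroup of finite index in $\Out(F_n)$. It is of type $\FP$, with $\cd G=2n-3$ \cite{culler86}. Let $K$ be the intersection of the given subgroup with $G$. Then $K$ is of type $\FP$, and we may assume $\cd K\ge1$.

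Let $x_1,\dots,x_n$ be a basis of $F_n$, and put $F=\langle x_1,x_2\rangle$. The automorphisms
$$x_1\mapsto x_1,\qquad x_2\mapsto x_2x_1^m,\qquad x_i\mapsto u_ix_iv_i\quad(3\le i\le n),$$
with $m\in\Z$ and $u_i,v_i\in F$, form a group $F^{2n-4}\rtimes\Z$ that embeds in $\Out(F_n)$. Those with all $u_i,v_i\in\langle x_1\rangle$ form a subgroup $A\cong\Z^{2n-3}$. By Corollary~\ref{cor:rank} there is an element $1\ne z\in K\cap A$.

Conjugation by $z$ preserves each of the $2n-4$ factors $F$. It acts non-trivially on all of them if $m\ne0$. If $m=0$, it acts non-trivially on those in which $z$ has a non-trivial coordinate. Taking a commutator, we see that $K$ meets some factor non-trivially. The automorphisms permuting and inverting $x_3,\dots,x_n$ permute the factors transitively, so $K$ meets all of them. Thus $K$ contains $\Z^{2n-4}$.

By Lemma~\ref{lem:add}, $Q=\Out(F_n)/K$ has $\dim Q\in\{0,1\}$. If $\dim Q=1$ then $Q$ has more than one end, and by Stallings' theorem it acts on a tree with no global fixed point. This is impossible, because $\Out(F_n)$ has property FA for $n\ge3$ \cite{culler96}. So $Q$ is finite.
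\end{proof}

\begin{remark}
Several questions remain. Our proofs use normality in the whole group. In genus zero this reduces four-holed spheres to partitions, and in higher genus it provides the involutions. We do not know whether the theorems hold for subgroups that are normal only in a subgroup of finite index. We also do not know whether Theorem~\ref{thrm:closed} holds over $\Q$, or what the optimal degrees are in Theorems~\ref{thrm:closed} and~\ref{thrm:out}. Finally, one may ask whether every normal subgroup excluded by these theorems has an infinitely generated homology group, as the Torelli group does.
\end{remark}

\end{document}
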